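# A short proof that Suzuki groups are expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of the theorem of Breuillard, Green and Tao that the Suzuki groups have two-generator Cayley graphs forming a family of expanders, and that random pairs of generators work. We prove more: every generating pair of logarithmic girth expands. Apart from Suzuki's classical description of his groups, the proof uses only counting and linear algebra. The main new step extracts, from a set of small boundary, a slowly growing set that contains the generators.

## 1. Introduction

A finite graph is an *$\varepsilon$-expander* if every set $X$ of at most half its vertices has at least $\varepsilon|X|$ neighbours outside $X$. For elements $a,b$ of a group $G$, put $S=\{a^{\pm1},b^{\pm1}\}$. The Cayley graph $\operatorname{Cay}(G,S)$ joins $x$ to $xs$ for each $s\in S$. Call $(a,b)$ *free up to length $\ell$* if $w(a,b)\ne1$ for every nontrivial reduced word $w$ of length at most $\ell$. Throughout, $q=2^{2m+1}\ge8$, and $\log$ is the natural logarithm.

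**Theorem A** (Breuillard–Green–Tao [5]). *There is $\varepsilon>0$ such that every Suzuki group $G=\operatorname{Sz}(q)$ has a generating pair $a,b$ for which $\operatorname{Cay}(G,S)$ is an $\varepsilon$-expander. A uniformly random pair has this property with probability tending to $1$ as $q\to\infty$.*

We deduce this, with failure probability $O(q^{-1/5})$, from a deterministic statement.

**Theorem B.** *For every $\kappa>0$ there is $\varepsilon>0$ with the following property. If $a,b$ generate $G=\operatorname{Sz}(q)$ and are free up to length $\kappa\log q$, then $\operatorname{Cay}(G,S)$ is an $\varepsilon$-expander.*

All constants are effective.

### Previous results

Kassabov, Lubotzky and Nikolov [12] showed that the nonabelian finite simple groups other than the Suzuki groups can be made into uniform expanders. Theorem A supplied the missing family. Breuillard, Green, Guralnick and Tao [3] extended Theorem A to all simple groups of Lie type of bounded rank. Becker and Breuillard [1] showed that, for each $\gamma>0$, all but $O(q^\gamma)$ conjugacy classes of generating pairs in these groups expand uniformly. For $\operatorname{SL}_2(p)$ with $p$ prime, the analogue of Theorem B is due to Bourgain and Gamburd [2].

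The proofs of Theorem A known to me [1, 3, 5] all follow the method of [2]. Besides a lower bound for character degrees, they need three ingredients:

1. $\ell^2$-flattening, based on the noncommutative Balog–Szemerédi–Gowers theorem;
2. the product theorem for groups of Lie type [4, 16], proved using algebraic geometry;
3. non-concentration of the random walk on all proper subgroups, including subfield subgroups. This is the main work of [5].

### What is new

The present proof invokes none of these three results. The first is replaced by a counting lemma about edge boundaries, Lemma 1. It produces a slowly growing set that *contains $S$*. Such a set generates $G$, so the third ingredient is no longer needed. The second is replaced by a weaker growth statement with a short proof, given in full in Section 3. To my knowledge, Lemma 1, Theorem B and this route to Theorem A are new.

Several ideas are borrowed.

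- Averaging intersections of translates is a known device in isoperimetry; see for example [15].
- In Lemma 1, Step 2 is the easy, very dense case of the Balog–Szemerédi–Gowers argument, and Steps 3 and 4 follow Tao [19].
- Lemma 2 is a linear version of the Larsen–Pink inequality [14].
- Lemma 3 uses the torus argument developed in [4, 8, 16].
- Section 5 combines a standard isoperimetric bound for random walks (see [7]) with the multiplicity argument of Sarnak and Xue [17].
- The girth of random pairs was estimated in [6]. Our proof in Section 6 adapts [11] and the appendices of [5].

### Facts about Suzuki groups

Put $\theta=\sqrt{2q}=2^{m+1}$. Let $\tau$ be the $4\times4$ antidiagonal permutation matrix. In characteristic $2$, define

$$
u(x,x';y,y')=\begin{pmatrix}1&0&0&0\\ x&1&0&0\\ xy+x'&y&1&0\\ x^2y+xx'+y'&x'&x&1\end{pmatrix}.
$$

For $\mathbf x=(x_1,\dots,x_5)$ and $\mathbf y=(y_1,\dots,y_5)$ with $x_3y_3\neq0$, put

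$$
\Phi(\mathbf x,\mathbf y)=u(x_1,x_2;y_1,y_2)\,\operatorname{diag}\big(x_3y_3,\,x_3,\,x_3^{-1},\,(x_3y_3)^{-1}\big)\,\tau\,u(x_4,x_5;y_4,y_5).
$$

We use the following facts about $G=\operatorname{Sz}(q)$. They are due to Suzuki [18]; see also [10, Chapter XI] and, for the subgroup structure, [9].

- **(S1)** $G$ is a simple subgroup of $\operatorname{SL}_4(\mathbb F_q)$ of order $q^2(q^2+1)(q-1)<q^5$. The $q^4(q-1)$ matrices $\Phi(\mathbf x,\mathbf x^\theta)$, with $\mathbf x\in\mathbb F_q^5$ and $x_3\ne0$, are distinct elements of $G$. Here $\mathbf x^\theta=(x_1^\theta,\dots,x_5^\theta)$.
- **(S2)** Every element has odd order or order dividing $4$. Call the centralizer of a nonidentity element of odd order a *torus*. A torus is cyclic of order $q-1$ or $q\pm\theta+1$. It is the centralizer of each of its nonidentity elements, and it has index at most $4$ in its normalizer.
- **(S3)** Every nontrivial irreducible complex representation has dimension at least $(q-1)\theta/2\ge q^{3/2}/2$.
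- **(S4)** There are at most $4+\log_2q$ conjugacy classes of maximal subgroups: four solvable classes, and at most one class for each proper subfield. Every maximal subgroup has index at least $q^2+1$.

Fact (S4) is used only to see that random pairs generate $G$.

## 2. From small boundary to slow growth

In this section $G$ is any finite group and $S=S^{-1}$ is a subset. Write $P^n$ for the set of products of $n$ elements of $P$. The size of the edge boundary of $X\subseteq G$ is

$$
\beta(X)=|\{(x,s)\in X\times S:\ xs\notin X\}|.
$$

**Lemma 1.** *Let $0<\eta\le1/4$ and $K\ge1$. Suppose that $X\subseteq G$ has size $N\ge1$ and $\beta(X)\le\eta N$, whereas*

$$
\beta(Y)\ge24\eta|Y|\quad\text{whenever } |Y|<N/K.
$$

*Put $R=16K^2$. Then there is a symmetric set $P\supseteq S\cup\{1\}$ with*

$$
|P|\ge N/R\qquad\text{and}\qquad |P^n|\le R^{2n+1}N\quad\text{for all }n\ge1.
$$

*Proof.* **Step 1: most quotients of elements of $X$ lie in a small set.** An edge leaving $X\cap gX$ either leaves $X$ from a point of $gX$, or leaves $gX$ from a point of $X$. Any given point lies in $gX$ for exactly $N$ values of $g$. So, summed over $g$, there are $N\beta(X)$ edges of the first kind. Translating by $g^{-1}$ gives the same count for the second kind. Hence

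$$
\sum_{g\in G}\beta(X\cap gX)\le2N\beta(X)\le2\eta N^2. \tag{1}
$$

Let $Q=\{g:|X\cap gX|\ge N/K\}$. The number $|X\cap gX|$ counts the pairs $(x,y)\in X\times X$ with $xy^{-1}=g$, so $|Q|\le KN$. For $g\notin Q$, the hypothesis applies to $Y=X\cap gX$. Thus (1) gives

$$
|\{(x,y)\in X\times X:xy^{-1}\notin Q\}|=\sum_{g\notin Q}|X\cap gX|\le N^2/12. \tag{2}
$$

**Step 2: a large subset of $X$ has few quotients.** Let $A$ consist of those $x\in X$ for which $xy^{-1}\in Q$ for at least $2N/3$ elements $y\in X$. By (2), $|X\setminus A|\le N/4$.

Put $D=AA^{-1}$. Given $x,x'\in A$, at least $N/3$ elements $y$ satisfy $(xy^{-1},x'y^{-1})\in Q\times Q$. These pairs are distinct, and each of them determines $xx'^{-1}$. Therefore

$$
|D|\le 3|Q|^2/N\le3K^2N.
$$

**Step 3: the set $P$.** Let $\rho(g)=|A\cap Ag|$, the number of pairs $(x,y)\in A\times A$ with $x^{-1}y=g$. Define

$$
P=\{g:\rho(g)\ge N/R\}.
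$$

This set is symmetric and contains $1$. It contains each $s\in S$, because

$$
\rho(s)\ge|X\cap Xs|-2|X\setminus A|\ge(1-\eta)N-N/2\ge N/4.
$$

The equations $x^{-1}y=x'^{-1}y'$ and $x'x^{-1}=y'y^{-1}$ are equivalent. Counting their solutions in $A$ and applying Cauchy–Schwarz, we get

$$
\sum_g\rho(g)^2=\sum_{g\in D}|A\cap gA|^2\ge\frac{|A|^4}{|D|}\ge\frac{3N}{R}|A|^2.
$$

On the other hand, $\rho\le|A|$ and $\sum_g\rho(g)=|A|^2$, so $\sum_g\rho(g)^2\le(|P|+N/R)|A|^2$. Hence $|P|\ge N/R$.

**Step 4: the powers of $P$.** Fix $z\in A$. For each $g\in P^n$, fix a factorization $g=p_1\cdots p_n$ with $p_i\in P$. There are at least $(N/R)^n$ ways to choose $x_i,y_i\in A$ with $p_i=x_i^{-1}y_i$ for all $i$. Each choice gives an expression

$$
zgz^{-1}=(zx_1^{-1})(y_1x_2^{-1})\cdots(y_{n-1}x_n^{-1})(y_nz^{-1})
$$

with $n+1$ factors in $D$. The list of factors determines $g$, hence the $p_i$, and then successively $x_1,y_1,\dots,x_n,y_n$. Thus

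$$
|P^n|(N/R)^n\le|D|^{n+1}\le(RN)^{n+1}.\qquad\blacksquare
$$

## 3. Generating sets grow

From now on $G=\operatorname{Sz}(q)$ and $\delta=2^{-15}$.

A *flat* is a nonempty proper subset of $G$ obtained by intersecting $G$ with an affine subspace of the $16$-dimensional matrix space $M_4(\mathbb F_q)$. Its *dimension* is that of its affine span, and is at most $15$. A flat is the intersection of $G$ with its own affine span, so a flat properly contained in another has smaller dimension. Left and right translates of flats are flats, as are nonempty intersections of flats.

**Lemma 2.** *If $B$ is a symmetric generating set of $G$ and $V$ is a flat, then $|B\cap V|\le2|B^3|^{1-\delta}$.*

*Proof.* We claim that, for some $s\in B$, the equation $sVx^{-1}=V$ has at most one solution $x\in G$. Suppose not, and consider the subgroup

$$
H=\{(g,x)\in G\times G:gVx^{-1}=V\}.
$$

Its first projection is surjective, since $B$ generates $G$, and is not injective. Hence $|H|>|G|$, and the second projection is not injective either. So the subgroup $\{g:(g,1)\in H\}$ is nontrivial. It is normal in $G$ because the first projection is surjective. By simplicity it equals $G$. Then $V=GV=G$, a contradiction. This proves the claim.

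Let $m_d$ be the maximum of $|B\cap V|$ over flats of dimension at most $d$. Then $m_0=1$. Let $V$ have dimension at most $d$, where $d\ge1$, and choose $s$ as in the claim. Put $Y=B\cap V$ and consider the map

$$
Y\times Y\to B^3,\qquad (y,y')\mapsto y^{-1}sy'.
$$

A pair in the fibre over $x$ is determined by $y$, which lies in $B\cap V\cap sVx^{-1}$. The sets $V$ and $sVx^{-1}$ have the same size, and they differ for all but at most one $x$. When they differ, their intersection is empty or a flat of dimension at most $d-1$. Therefore

$$
|Y|^2\le|Y|+|B^3|\,m_{d-1}\le2|B^3|\,m_{d-1}.
$$

By induction, $m_d\le(2|B^3|)^{1-2^{-d}}$. Take $d=15$. $\blacksquare$

**Lemma 3.** *If $P$ is a symmetric generating set of $G$ containing $1$, then*

$$
|P|\le2|P^{18}|^{1-\delta}\qquad\text{or}\qquad |P^2|\ge q^4/8.
$$

*Proof.* The trace is not constant on $G$: it is $0$ at the identity, and $1$ at $\Phi(\mathbf x,\mathbf x^\theta)$ for $\mathbf x=(0,1,1,0,0)$. So its nonempty level sets are flats. Suppose the first alternative fails. Lemma 2 with $B=P^6$ then shows that

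$$
\text{fewer than }|P|\text{ elements of }P^6\text{ have any given trace.} \tag{3}
$$

Call a torus *occupied* if it contains a nonidentity element of $P^2$. Elements of order dividing $4$ are unipotent and have trace $0$. By (3) and (S2), $P$ contains a nonidentity element of odd order. So an occupied torus exists.

Let $T$ be any occupied torus, let $1\ne g\in T\cap P^2$, and let $p\in P$. Put $h=pgp^{-1}\in P^4$. The elements $xhx^{-1}$ with $x\in P$ lie in $P^6$ and have the same trace. By (3), $xhx^{-1}=yhy^{-1}$ for some distinct $x,y\in P$. Then

$$
1\ne x^{-1}y\in P^2\cap C_G(h)=P^2\cap pTp^{-1}.
$$

Thus $pTp^{-1}$ is occupied. Since $P$ generates $G$, every conjugate of $T$ is occupied.

By (S2), distinct tori meet trivially, and $|T|\le q+\theta+1\le2(q-1)$. Hence

$$
|P^2|\ge|G:N_G(T)|\ge\frac{|G|}{8(q-1)}\ge\frac{q^4}8.\qquad\blacksquare
$$

## 4. Sets of size at most $q^{15/4}$ expand

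In this section and the next, $a,b$ satisfy the hypotheses of Theorem B. A connected graph on $G$ is a $2/|G|$-expander, so we may assume that $q$ is large in terms of $\kappa$. In particular, the Cayley graph is simple and $4$-regular.

**Proposition 4.** *There is $\eta=\eta(\kappa)\in(0,1)$ such that $\beta(X)\ge\eta|X|$ whenever $|X|\le q^{15/4}$.*

*Proof.* For $j\ge0$, let $N_j$ be the least size of a nonempty set $X$ with $\beta(X)\le24^{-j}|X|$. Since $\beta(G)=0$, these numbers exist, and

$$
N_0\le N_1\le N_2\le\dots\le|G|<q^5.
$$

It suffices to find $J=J(\kappa)\ge 1$ with $N_J>q^{15/4}$, and to take $\eta=24^{-J}$.

*A lower bound for $N_0$.* The condition $\beta(X)\le|X|$ says that $X$ spans at least $3|X|/2$ edges. Take a smallest nonempty such set $X$; necessarily $|X|\ge4$. In the induced graph on $X$, the condition would survive the deletion of a vertex of degree at most $1$, or of two adjacent vertices of degree $2$. So neither configuration occurs. Consequently, every nonbacktracking path in $X$ has at least two nonbacktracking extensions by two steps.

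Put $k=\lfloor(\kappa/4)\log q\rfloor$. At least $2^k$ nonbacktracking paths of length $2k$ in $X$ start at a given vertex. Their endpoints are distinct, because $(a,b)$ is free up to length $4k$. Since $(\log2)/4>1/6$, for large $q$ we obtain

$$
N_0\ge2^k\ge q^{\kappa/6}.
$$

*A step at which $N_j$ barely grows.* Fix an integer $J$ such that

$$
380/J<\kappa\delta/6\qquad\text{and}\qquad 50/J<1/4.
$$

For some $0\le j<J$, the ratio $K=N_{j+1}/N_j$ is at most $q^{5/J}$. Take a set $X$ attaining $N=N_{j+1}$. Every set $Y$ of size less than $N/K=N_j$ has $\beta(Y)\ge24^{-j}|Y|$. So Lemma 1 applies, with $24^{-j-1}$ in place of $\eta$. It gives a symmetric set $P\supseteq S\cup\{1\}$ with

$$
|P|\ge N/R,\qquad |P^2|\le R^5N,\qquad |P^{18}|\le R^{37}N,\qquad\text{where } R\le16q^{10/J}.
$$

Since $P$ contains $S$, it generates $G$, and Lemma 3 applies. Its first alternative would give $N/R\le2R^{37}N^{1-\delta}$, and hence

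$$
q^{\kappa\delta/6}\le N^\delta\le2R^{38}=O(q^{380/J}).
$$

This is false for large $q$. So the second alternative holds, and for large $q$,

$$
N_J\ge N\ge\frac{q^4}{8R^5}\ge2^{-23}q^{4-50/J}>q^{15/4}.\qquad\blacksquare
$$

## 5. Proof of Theorem B

Put $M=q^{15/4}$ and $c=\eta^2/64$, with $\eta$ from Proposition 4. On $\ell^2(G)$, with counting measure, define

$$
Wf(x)=\frac12f(x)+\frac18\sum_{s\in S}f(xs).
$$

The operator $W$ is self-adjoint, has spectrum in $[0,1]$, and commutes with left translations. For real $f$, put

$$
\mathcal E(f)=\langle f-Wf,f\rangle=\frac18\sum_{\{x,y\}}(f(x)-f(y))^2,
$$

where the sum is over edges.

Let $h\ge0$ be supported on at most $M$ points. Apply Proposition 4 to the level sets of $h^2$, and then use Cauchy–Schwarz:

$$
\eta\|h\|^2\le\int_0^\infty\beta(\{h^2>t\})\,dt=\sum_{\{x,y\}}|h(x)^2-h(y)^2|\le\sqrt{8\mathcal E(h)}\sqrt{8\|h\|^2}.
$$

Thus $\mathcal E(h)\ge c\|h\|^2$.

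Now let $f$ be a probability distribution on $G$, and take $h=\max(f-1/M,0)$. This function is supported on at most $M$ points. It satisfies $\mathcal E(h)\le\mathcal E(f)$, and $h^2\ge f^2-2f/M$ pointwise. Hence $\mathcal E(f)\ge c(\|f\|^2-2/M)$. Since $\|Wf\|^2\le\langle Wf,f\rangle=\|f\|^2-\mathcal E(f)$, it follows that

$$
\|Wf\|^2-2/M\le(1-c)\big(\|f\|^2-2/M\big).
$$

The function $Wf$ is again a probability distribution. Starting from a point mass, iterate this inequality $n=\lceil c^{-1}\log M\rceil\le4c^{-1}\log q$ times. We get $\|W^n\mathbf 1_{\{x\}}\|^2\le3/M$ for every $x\in G$. Therefore

$$
\operatorname{tr}W^{2n}\le3|G|/M\le3q^{5/4}.
$$

Let $\lambda$ be the largest eigenvalue of $W$ on the functions of mean zero. Its eigenspace there is a representation of $G$, under left translation, with no nonzero invariant vector. By (S3), it has dimension at least $q^{3/2}/2$. So for large $q$,

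$$
\lambda^{2n}\le6q^{-1/4}\le q^{-1/8},\qquad\text{and hence}\qquad\lambda\le e^{-c/64}.
$$

Finally, if $|X|\le|G|/2$, then

$$
\frac{\beta(X)}8=\mathcal E(\mathbf 1_X)\ge(1-\lambda)|X|\Big(1-\frac{|X|}{|G|}\Big)\ge\frac{(1-\lambda)|X|}2.
$$

So $X$ has at least $\beta(X)/4\ge(1-e^{-c/64})|X|$ neighbours outside $X$. Since $c$ depends only on $\kappa$, this proves Theorem B. $\blacksquare$

## 6. Random pairs and the proof of Theorem A

**Lemma 5.** *A uniformly random pair in $G$ is free up to length $\ell=\frac14\log q$ with probability $1-O(q^{-1/5})$.*

*Proof.* Let $w$ be a nontrivial reduced word of length at most $\ell$.

*The word is not a law over $\mathbb F_2(t)$.* For $p\in\mathbb F_2[t]$, put

$$
U_p=\begin{pmatrix}1&p\\0&1\end{pmatrix},\qquad L_p=\begin{pmatrix}1&0\\p&1\end{pmatrix},\qquad a_0=U_tL_t,\qquad b_0=U_{t^2}L_{t^2}.
$$

We have $U_p^{-1}=U_p$ and $L_p^{-1}=L_p$. Expand $w(a_0,b_0)$ and merge adjacent factors of the same type. Since $w$ is reduced, the result is a nonempty alternating product of matrices $U_p$ and $L_p$ with $p\in\{t,t^2,t+t^2\}$. Apply these factors successively to the column vector with entries $1,1$. Each factor raises the degree of the coordinate it changes above the degree of the other coordinate. Hence $w(a_0,b_0)\ne I$.

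*A nonzero polynomial.* Regard the twenty coordinates of $\mathbf x,\mathbf y,\mathbf x',\mathbf y'$ as indeterminates. Since $\det\Phi=1$, the entries of

$$
w\big(\Phi(\mathbf x,\mathbf y),\Phi(\mathbf x',\mathbf y')\big)-I \tag{4}
$$

are Laurent polynomials over $\mathbb F_2$, with only $x_3,y_3,x_3',y_3'$ inverted. When $x_1=x_2=x_4=x_5=0$, the matrix $\Phi(\mathbf x,\mathbf y)$ preserves the span of the second and third basis vectors, and acts on it by

$$
\begin{pmatrix}x_3y_4&x_3\\ x_3^{-1}+x_3y_1y_4&x_3y_1\end{pmatrix}.
$$

Every element of $\operatorname{SL}_2(\mathbb F_2(t))$ with nonzero upper right entry has this form, including $a_0$ and $b_0$. So some entry of (4) is nonzero. Clearing its denominators gives a nonzero polynomial $F$ of total degree $O(\ell)$.

*Counting zeros.* For large $q$ we have $\deg F<\theta$. By uniqueness of base-$\theta$ expansions, the substitutions $y_i=x_i^\theta$ and $y_i'=(x_i')^\theta$ send distinct monomials of $F$ to distinct monomials. They therefore turn $F$ into a nonzero polynomial in ten variables, of degree $O(\ell\theta)$.

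By the Schwartz–Zippel lemma, a nonzero polynomial of total degree $d$ vanishes on at most a proportion $d/q$ of $\mathbb F_q^{10}$. So $O(\ell\theta q^9)$ pairs of matrices of the form in (S1) satisfy $w(a,b)=1$. These make up a proportion $O(\ell q^{-1/2})$ of $G\times G$.

The probability that $a$ or $b$ is not of that form is at most $2/(q^2+1)$. There are $O(3^\ell)$ words to consider. The total failure probability is thus

$$
O\big(q^{-2}+3^\ell\ell q^{-1/2}\big)=O(q^{-1/5}),
$$

since $(\log3)/4<0.28$. $\blacksquare$

**Proof of Theorem A.** A maximal subgroup of index $i$ has at most $i$ conjugates, so a random pair lies in one of them with probability at most $1/i$. By (S4), a random pair fails to generate $G$ with probability at most

$$
\frac{4+\log_2q}{q^2+1}<1.
$$

Combine this with Lemma 5 and Theorem B for $\kappa=1/4$. With probability $1-O(q^{-1/5})$, a random pair generates $G$ and gives an $\varepsilon$-expander, for an absolute $\varepsilon>0$. In particular, such a pair exists for all large $q$.

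For each of the finitely many remaining $q$, a generating pair exists by the last display, and it gives a $2/|G|$-expander. Decreasing $\varepsilon$ completes the proof. $\blacksquare$
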